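# Tautological relations in genus two: Chow groups versus cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Pixton's relations are all the tautological relations in the Chow ring of $\mathcal M_{2,n}^{ct}$ for every $n$, and of $\overline{\mathcal M}_{2,n}$ for $n\le 13996$. The latter holds for every $n$ if Maeda's conjecture holds. We also prove that all cohomological tautological relations on $\overline{\mathcal M}_{2,n}$ hold in Chow if and only if $n\le13$. In particular, the tautological ring does not always inject into cohomology.

## 1. Introduction

Chow groups and cohomology have rational coefficients, extended to $\mathbb C$ when we use differential forms. Let $\mathsf P^*(\overline{\mathcal M}_{g,n})$ be the strata algebra modulo Pixton's 3-spin relations [Pi]. These relations hold in cohomology [PPZ] and in Chow [Ja], so there are maps
$$\mathsf P^*(\overline{\mathcal M}_{g,n})\twoheadrightarrow R^*(\overline{\mathcal M}_{g,n})\to H^{2*}(\overline{\mathcal M}_{g,n}).$$
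The relations are *complete in Chow* if the first map is injective, and *complete in cohomology* if the composite is. For curves of compact type ($ct$) or with rational tails ($rt$), we define $\mathsf P^*$ by also setting all graphs not of that type to zero.

Belorousski and Pandharipande [BP] found a codimension 2 relation on $\overline{\mathcal M}_{2,3}$ whose existence in cohomology was forced by a computation of Getzler. They proved that it holds in Chow. Their theorem is a first case of two problems: to find all relations in genus two, and to decide which cohomological relations hold in Chow.

### Previous results

The best results known to me are the following.

* Pixton's relations are complete on $\overline{\mathcal M}_{2,n}$ for $n\le4$, and on certain invariant subspaces for $n=5,6$ [BeW, Prop. 5.2]. For completeness results in compact type, see [CLS]. Tavakol [Ta] determined $R^*(\mathcal M^{rt}_{2,n})$.
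* The map $R^*(\overline{\mathcal M}_{2,n})\to H^*$ is injective for $n\le9$ [CL].
* Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt [CKPPPS] found a codimension 9 cohomological relation $\mathsf Q$ on $\overline{\mathcal M}_{2,14}$ that is not a Pixton relation. They ask whether it holds in Chow (Question 1.5), and show that a conjecture of Harder implies that it does not. They also mention unverified crystalline computations towards this nonvanishing. Their Question 1.8 asks whether Pixton's relations are complete in cohomology when $g+n<16$.
* A counterexample to completeness in Chow has been announced in genus $10^{60}$ [OAI].

### New results

**Theorem A.**

1. *For every $n$, Pixton's relations are complete on $\mathcal M^{ct}_{2,n}$, in Chow and in cohomology.*
2. *For $n\le13996$, they are complete in Chow on $\overline{\mathcal M}_{2,n}$.*
3. *The map $R^*(\overline{\mathcal M}_{2,n})\to H^*(\overline{\mathcal M}_{2,n})$ is injective if and only if $n\le13$.*
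4. *The class $\mathsf Q$ is nonzero in Chow. For $n=14$, the kernel in (3) has dimension $429$ and is spanned by the $\mathfrak S_{14}$-translates of $\mathsf Q$.*

Theorem A is unconditional. It answers Question 1.5 and the genus two case of Question 1.8. Together with [CKPPPS, Thm. 1.7(ii)], part (4) shows that $R^*(\overline{\mathcal M}_{g,n})\to H^*$ is not injective whenever $g\ge2$ and $g+n\ge16$.

Parts (2)–(4) come from a more precise statement. Let $S_k$ be the space of cusp forms of weight $k$ for $\mathrm{SL}_2(\mathbb Z)$. "Eigenform" means normalized Hecke eigenform. Consider the condition

> $(N_k)$ Every Galois orbit of eigenforms in $S_k$ contains an $f$ with $\operatorname{ord}_{s=k/2}L(f,s)\le1$.

We show in §8 that $(N_k)$ holds for $k\le14000$, and for all $k$ under Maeda's conjecture.

Let $V_{a,b}$ denote the irreducible representation of $\mathrm{Sp}_4$ of highest weight $(a,b)$, and also the associated variation of Hodge structure of weight $a+b$ on $\mathcal A_2=\mathcal M_2^{ct}$. Let $C[n]$ be the fibre of $\mathcal M^{rt}_{2,n}\to\mathcal M_2$ over a curve $C$.

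**Theorem B.** *Assume $(N_k)$ for all $k\le n+4$. Then Pixton's relations are complete in Chow on $\overline{\mathcal M}_{2,n}$. As representations of $\mathfrak S_n$,*
$$\ker\big(R^j(\overline{\mathcal M}_{2,n})\to H^{2j}\big)\cong\bigoplus_{a\text{ odd}}\operatorname{Hom}_{\mathrm{Sp}_4}\big(V_{a,a},H^{2j-4}(C[n])\big)^{\oplus\dim S_{2a+4}}.$$

### Method

Sections 3 and 4 reduce the problem to classes in $H^3(\mathcal A_2,V_{a,a})$, following the weight method of [Pe1]. These classes also underlie [CKPPPS]. Sections 5–7 use a height pairing to show that they do not come from rational equivalences.

The idea that the constant term of an Eisenstein series should compute such a height is Harder's [Ha]; see also [BC]. We extract the height using the squaring map of a torus at the cusp, in the spirit of Tate's canonical heights. We do not prove that Harder's extension is non-split in any realization.

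## 2. Results used

We freely use Deligne's mixed Hodge theory, together with the following facts.

**(P1)** Pixton's relations form ideals that are stable under pullback and pushforward by gluing and forgetful maps [Pi]. They contain the double ramification relations [CJ].

**(P2)** The map $\mathsf P^*(\overline{\mathcal M}_{g,n})\to H^{\rm even}$ is an isomorphism for $g\le1$ [Ke, Pe1], and for $g=2$, $n\le4$ [BeW, Pe3]. Pixton's relations are complete in cohomology on $\mathcal M^{ct}_{1,n}$ [CLS].

**(C1)** [Pe3] Let $\pi:\mathcal M^{ct}_{2,n}\to\mathcal A_2$ and $i:\operatorname{Sym}^2\mathcal A_1\to\mathcal A_2$ be the natural maps. Then $R\pi_*\mathbb Q\cong\bigoplus_q(\mathbb A^q\oplus i_*\mathbb B^q)[-q]$, where $\mathbb A^q$ and $\mathbb B^q$ have weight $q$ and are sums of Tate twists of symplectic local systems.

**(C2)** [Pe3] For $\mathcal M^{ct}_{1,n}\to\mathcal M_{1,1}$ and $\mathcal M^{rt}_{2,n}\to\mathcal M_2$, restriction identifies the tautological cohomology with the monodromy invariants of a fibre.

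**(C3)** [Pe2, Thm. 2.1, dualized] If $p$ is odd and $p\ne3$, or if $a+b$ is odd, then $H^p(\mathcal A_2,V_{a,b})=0$. The group $\operatorname{gr}^W_{a+b+4}H^3(\mathcal A_2,V_{a,b})$ vanishes unless $a=b$. The dimension of
$$\mathcal E_a:=\operatorname{gr}^W_{2a+4}H^3(\mathcal A_2,V_{a,a})$$
is the number of eigenforms $f\in S_{2a+4}$ with $L(f,a+2)=0$. For odd $a$:

* $\dim\mathcal E_a=\dim S_{2a+4}$ and $H^2(\mathcal A_2,V_{a,a})=0$;
* the only weights of $H^3(\mathcal A_2,V_{a,a})$ above $2a+4$ are $3a+4$, with Hodge types $(2a+3,a+1)$ and $(a+1,2a+3)$, and $4a+6$, with a one-dimensional graded piece.

**(C4)** [Pe3] The group $H^0(\operatorname{Sym}^2\mathcal A_1,V_{a,b})$ vanishes unless $a=b$ is even, in which case it is one-dimensional. Its Gysin map to $H^2(\mathcal A_2,V_{a,a})$ then vanishes exactly when $a=2$. Hence $H^1(\mathcal M_2,V_{a,b})=0$, except that $H^1(\mathcal M_2,V_{2,2})=\mathbb Q(-3)$.

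The only computer calculations we rely on are those of [BeW] for $n\le 4$ and of [GM] for Maeda's conjecture.

## 3. Compact type

Put $X=\mathcal M^{ct}_{2,n}$ and $X^\circ=\mathcal M^{rt}_{2,n}$.

For $n\le4$, Pixton's relations are complete in cohomology on both spaces. Indeed, a class on $\overline{\mathcal M}_{2,n}$ that vanishes on one of these open sets is pushed forward from the normalizations of the removed divisors. Their cohomology is tautological, so (P2) applies.

**Lemma 3.1.** *For all $n$, restriction gives an isomorphism $\mathsf P^*(X^\circ)\cong H^*(C[n])^{\mathrm{Sp}_4}$.*

*Proof.* We check that Tavakol's relations [Ta] are Pixton relations. Let $D_I$ be the divisor on which the markings in $I$ lie on a rational tail. Let $2o_i$ be the pullback of $\psi$ from $\mathcal M_{2,\{i\}}$. Put
$$\delta_{ij}=\sum_{I\ni i,j}D_I,\qquad b_{ij}=\delta_{ij}-o_i-o_j.$$
The classes $o_i$ and $D_I$ generate $\mathsf P^*(X^\circ)$. This follows from the pullback formulas for $\psi$ and $\kappa$, the genus zero relations, and $\mathsf P^*(\mathcal M_2)=\mathbb Q$.

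By the fundamental theorems of invariant theory, $H^*(C^n)^{\mathrm{Sp}_4}$ is generated by the $o_i$ and $b_{ij}$, subject to
$$o_i^2=o_ib_{ij}=0,\quad b_{ij}^2=-4o_io_j,\quad b_{ij}b_{il}=o_ib_{jl},\quad \sum b_{i_1i_2}b_{i_3i_4}b_{i_5i_6}=0.$$
The last sum runs over the 15 pairings of any six indices. All the other relations involve at most three markings, so they hold in $\mathsf P^*(X^\circ)$ by (C2) and the case $n\le4$.

For integers $m_1,\dots,m_7$ with sum zero, the double ramification relation on $\mathcal M^{rt}_{2,7}$ is $\Theta^3=0$, where
$$\Theta=\tfrac12\sum m_i^2\psi_i-\tfrac12\sum_I\Big(\sum_{i\in I}m_i\Big)^2D_I=2\sum m_i^2o_i-\sum_{i<j}m_im_jb_{ij}.$$
Multiply by $o_7$, forget the seventh marking, and take the coefficient of $m_1\cdots m_6$. The result is $-6$ times the six-index relation, which therefore holds in $\mathsf P^*$ by (P1).

By [FM], the ring $H^*(C[n])$ is the quotient of $H^*(C^n)[D_I]$ by three kinds of relations:

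* $D_ID_J=0$ unless $I$ and $J$ are nested or disjoint;
* the diagonal class $\delta_{ij}$ equals $\sum_{I\ni i,j}D_I$;
* $J_ID_I=0$, where $J_I$ is the kernel of restriction to the $I$-diagonal of $C^n$.

The invariant part of $J_I$ is generated by $o_i-o_j$, $\delta_{ij}+2o_i$ and $\delta_{il}-\delta_{jl}$, for $i,j\in I$. These classes annihilate $D_I$ in $\mathsf P^*(X^\circ)$, by the intersection rules for strata and the genus zero relations.

Taking invariants, we obtain a surjection $H^*(C[n])^{\mathrm{Sp}_4}\to\mathsf P^*(X^\circ)$ whose composite with restriction is the identity. ∎

Let $\Delta=X\setminus X^\circ$. A *boundary expression* is a linear combination $x$ of decorated trees with two genus one vertices. It has a class $[x]\in H^*_\Delta(X)$, compatibly with forgetful pullback and with multiplication by tautological classes.

Choose a small disc $\mathbb D\to\mathcal M_2^{ct}$ transverse to the boundary at a curve $E_1\cup E_2$. Let $\mathcal F$ be the central fibre of $X_{\mathbb D}\to\mathbb D$. Restriction gives a map
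$$\rho:H^*_\Delta(X)\to H^*_{\mathcal F}(X_{\mathbb D})=H_{2n+2-*}(\mathcal F).$$

**Lemma 3.2.** *If $\rho[x]=0$, then $x=0$ in $\mathsf P^*(X)$.*

*Proof.* For $A\subset\{1,\dots,n\}$, put $\Delta_A=\mathcal M^{ct}_{1,A\cup\star}\times\mathcal M^{ct}_{1,A^c\cup\bullet}$. The variety $\mathcal F$ has simple normal crossings. Its components are the fibres $\mathcal F_A$ of the $\Delta_A$ over $(E_1,E_2)$. Its double intersections are the fibres of the products $\Delta_{A,A'}$, for $A\subsetneq A'$, that parametrize chains of curves of genera $1,0,1$.

By (P2) and (C2), for each of these products the tensor product of the rings $\mathsf P^*$ of its factors is the $\mathrm{SL}_2\times\mathrm{SL}_2$-invariant cohomology of its fibre.

Write $x$ as the pushforward of a family $(x_A)$ of classes on the $\Delta_A$, symmetric under exchange of the two sides. Then $\rho[x]$ is twice the image of $(x_A|_{\mathcal F_A})$ in the sequence
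$$\bigoplus H_*(\mathcal F_A\cap\mathcal F_{A'})\to\bigoplus H_*(\mathcal F_A)\to H_*(\mathcal F).$$
This sequence is exact because the Mayer–Vietoris spectral sequence degenerates at $E_2$. By semisimplicity, an invariant element in the image of the first map has an invariant preimage.

So $(x_A)$ is a sum of terms, each the difference of the pushforwards to $\Delta_A$ and to $\Delta_{A'}$ of one tautological class on $\Delta_{A,A'}$. Each such difference pushes forward to zero in the strata algebra. ∎

**Proof of Theorem A(1).** By Lemma 3.1, an element of the kernel of $\mathsf P^j(X)\to H^{2j}(X)$ is represented by a boundary expression $x$. Then $[x]=\delta y$ for some $y\in H^{2j-1}(X^\circ)$, where $\delta$ is the connecting map.

The Leray spectral sequence of $X^\circ\to\mathcal M_2$ degenerates, and the hyperelliptic involution kills its odd rows. Hence there is an exact sequence
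$$0\to H^3(\mathcal M_2,\mathbb A^{2j-4})\to H^{2j-1}(X^\circ)\to H^1(\mathcal M_2,\mathbb A^{2j-2})\to0.$$
The subspace restricts to zero over the punctured disc, so $\rho\delta$ kills it. By (C4), only the $V_{2,2}$-isotypic part of $H^*(C[n])$ contributes to the quotient.

The presentation in [FM] and Weyl's decomposition of tensor powers describe this isotypic part. It is spanned by products of invariant classes with pullbacks of copies of $V_{2,2}\subset H^4(C[4])$. Thus, modulo the subspace,
$$y=\sum t_i\,\pi_i^*y_i,\qquad y_i\in W_6H^5(\mathcal M^{rt}_{2,4}),$$
where the $t_i$ are tautological and the $\pi_i$ are forgetful maps.

The class $\delta y_i$ lies in the lowest weight part of $H^6_\Delta(\mathcal M^{ct}_{2,4})$. It therefore comes from the cohomology of the compactified $\Delta_A$, which is tautological. So $\delta y_i=[x_i]$ for a boundary expression $x_i$. This expression vanishes in $H^*(\mathcal M^{ct}_{2,4})$, and hence in $\mathsf P^*(\mathcal M^{ct}_{2,4})$. Lemma 3.2, applied to $x-\sum t_i\pi_i^*x_i$, gives $x=0$. ∎

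## 4. Reduction to $\mathcal A_2$

Let $\bar Y$ be smooth and proper, and let $Y=\bar Y\setminus D$ be open. The sequence for cohomology with supports gives
$$G^j(Y):=\operatorname{gr}^W_{2j}H^{2j-1}(Y)=\ker\big(W_{2j}H^{2j}_D(\bar Y)\to H^{2j}(\bar Y)\big).$$
So a codimension $j$ cycle $Z$ that is supported on $D$ and homologically trivial on $\bar Y$ has a class $\nu(Z)\in G^j(Y)$.

Put $\bar X=\overline{\mathcal M}_{2,n}$.

**Proposition 4.1.** *There is a surjection*
$$\mu:G^j(X)\twoheadrightarrow\ker\big(\mathsf P^j(\bar X)\to H^{2j}(\bar X)\big)$$
*such that $\mu(\nu(z))=z$ for every homologically trivial combination $z$ of decorated graphs that are not trees. Moreover,*
$$G^j(X)=\bigoplus_{2a\le n}\mathcal E_a\otimes\operatorname{Hom}_{\mathrm{Sp}_4}\big(V_{a,a},H^{2j-4}(C[n])\big).\tag{1}$$

*Proof.* The normal crossings divisor $D=\bar X\setminus X$ has normalization $\overline{\mathcal M}_{1,n+2}/\mathfrak S_2$. So $W_{2j}H^{2j}_D(\bar X)$ is the quotient of $H^{2j-2}(\overline{\mathcal M}_{1,n+2})_{\mathfrak S_2}$ by the differences of the two pushforwards of classes on the double locus.

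The components of the ordered double locus are covered by $\overline{\mathcal M}_{0,n+4}$ and by products $\overline{\mathcal M}_{1,m+2}\times\overline{\mathcal M}_{0,n-m+2}$. Their even cohomology is tautological. By (P2), sending the class of $z$ to $z$ is therefore a well-defined map $W_{2j}H^{2j}_D(\bar X)\to\mathsf P^j(\bar X)$. Its restriction to $G^j(X)$ is $\mu$, and $\mu$ is surjective by Theorem A(1).

To compute $G^j(X)$, use (C1). A term involving $\mathbb B^q$ contributes in odd degree only through $H^1(\mathcal A_1,\operatorname{Sym}^m)\otimes H^0(\mathcal A_1,\mathbb Q)$ with $m\ge2$. By Eichler–Shimura its weights are $q+1$ and $q+m+2$, never $q+2$. By (C3), the terms involving $\mathbb A^q$ give (1). ∎

## 5. The cusp of a Kuga variety

Throughout §§5–7, fix an **odd** integer $a\geq1$ and put
$$r=a+2,\qquad k=2r,\qquad V=V_{a,a}.$$
Let $U$ be the $a$-th fibre power of the universal abelian surface over $\mathcal A_2$. It has dimension $2r-1$ and is uniformized by points $(\tau,z)\in\mathbb H_2\times(\mathbb C^2)^a$.

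Exponentiating the entries of $\tau$ and $z$ gives coordinates on a split torus $T$ of dimension $2r-1$. The group $\Lambda=\mathrm{GL}_2(\mathbb Z)\ltimes\mathbb Z^{2a}$ acts by
$$(\tau,z)\mapsto(h\tau h^t,hz),\qquad(\tau,z)\mapsto(\tau,z+\tau\lambda).$$
These maps are group automorphisms of $T$. They therefore normalize the compact torus $T_c$ and commute with the squaring map $\Phi(\tau,z)=(2\tau,2z)$.

For $t\geq 0$, let $\mathcal T_t\subset T(\mathbb C)$ be the set where $\operatorname{Im}\tau$ is positive definite and has minimum greater than $t$ on $\mathbb Z^2\setminus0$. This condition is convex, so $\mathsf H^*:=H^*(\mathcal T_t/\Lambda,\mathbb C)$ is independent of $t$.

We use the Faltings–Chai compactification of $U$ attached to a smooth admissible fan $\Sigma$ [FC, Ch. IV and VI.1]. It has the following properties.

* $\bar U$ is a smooth proper Deligne–Mumford stack over $\mathbb Z$. Its boundary $D=\bigcup D_i$ has relative normal crossings, with strata indexed by the $\Lambda$-orbits of cones. It maps to the Satake compactification $\mathcal A_2^*$.
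* Let $B$ be the reduced fibre over the zero-dimensional cusp. Over $\mathbb Z$, the completion of $\bar U$ along $B$ is the quotient by $\Lambda$ of the completion of the toric scheme $T_\Sigma$ along the orbits whose cones meet the positive definite locus.
* Over $\mathbb C$, this identification is induced by the uniformization. For $t\gg0$ it gives a basis of neighbourhoods $\Omega_t/\Lambda$ of $B$. Here $\Omega_t\subset T_\Sigma(\mathbb C)$ is stable under $T_c$, $\Lambda$ and $\Phi$, and $\Omega_t\cap T(\mathbb C)=\mathcal T_t$.

Subdivide $\Sigma$ barycentrically twice. Then $B$ is a union of some of the $D_i$. Each closed stratum in $B$ is a transverse intersection $D_S=\bigcap_{i\in S}D_i$, and is a finite quotient of a smooth proper toric scheme over $\mathbb Z$.

A *cusp cycle* is a rational combination of strata $D_S\subset B$ with $|S|=r$. Over $\mathbb C$ it has codimension $r$ and dimension $r-1$. Every cycle of this dimension on $B$ is rationally equivalent on $B$ to a cusp cycle.

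Call a form *invariant* if it is invariant under $T_c\rtimes\Lambda$. Write $\operatorname{Av}$ for averaging over $T_c$. It commutes with $\partial$, $\bar\partial$ and $\Phi^*$. Let $F^p$ denote the forms of holomorphic degree at least $p$.

**Lemma 5.1.** *Let $\Omega$ be $\Omega_t$ or $\mathcal T_t$.*

1. *Invariant forms compute $H^*(\Omega/\Lambda,\mathbb C)$. An exact invariant form in $F^p$ has an invariant primitive in $F^p$.*
2. *The operator $\Phi^*$ is diagonalizable on $\mathsf H^*$. The class of a closed invariant form in $F^p$ or $\bar F^p$ involves only eigenvalues $2^m$ with $m\ge p$.*

*Proof.* Invariant forms give a complex of fine sheaves on $\Omega/(T_c\rtimes\Lambda)$. Each $T_c$-orbit has a basis of neighbourhoods that are products of discs and annuli. On such a neighbourhood, averaging shows that invariant forms compute de Rham cohomology and have no higher Dolbeault cohomology.

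The invariant holomorphic forms there are constant combinations of products of the logarithmic differentials of the annulus coordinates. In particular they are closed. Let $\mathcal L^m$ be the sheaf of invariant holomorphic $m$-forms. Then the inclusion of $\bigoplus_m\mathcal L^m[-m]$, with zero differential, into the invariant de Rham complex is a filtered quasi-isomorphism. This proves (1).

For $\Omega=\mathcal T_t$, the cohomology of $\mathcal L^m$ is $H^*(\Lambda,\bigwedge^m\operatorname{Hom}(T,\mathbb G_m)\otimes\mathbb C)$, on which $\Phi^*$ acts by $2^m$. Since $\Phi^*$ commutes with complex conjugation, (2) follows. ∎

For invariant $(2r-2)$-forms on $\mathcal T_t$, write $\alpha\approx\alpha'$ if
$$\alpha-\alpha'=d\xi+\beta+\beta'$$
with $\xi,\beta,\beta'$ invariant, $\beta\in F^r$ and $\beta'\in\bar F^r$. An invariant $(r-1,r-1)$-form in $\operatorname{im}\partial+\operatorname{im}\bar\partial$ is $\approx0$.

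If $\alpha$ and $\alpha'$ are closed, then $d\beta=-d\beta'$ vanishes for reasons of type. Lemma 5.1 then gives:
$$\text{closed forms }\alpha\approx\alpha'\text{ have the same }2^{r-1}\text{-eigencomponent in }\mathsf H^{2r-2}.\tag{2}$$

We also use the *log forms* of [BKK, §2.1]. These are smooth forms on $U$ whose coefficients in a logarithmic frame, together with all their logarithmic derivatives, grow at most like powers of logarithms along $D$. They compute $H^*(U,\mathbb C)$ with its Hodge filtration. In particular, an exact log form in $F^p$ has a primitive in $F^p$, and likewise for $\bar F^p$.

## 6. Eisenstein forms

Write $z=\tau x+x'$ with $x,x'$ real. Constant forms in $dx,dx'$ represent the cohomology of the fibres of $U\to\mathcal A_2$. Let $V$ be the summand of their degree $2a$ cohomology generated by the top holomorphic form, and fix a $\mathrm{GSp}_4$-stable complement.

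In this way $V$-valued $m$-forms on $\mathbb H_2$ become scalar $(m+2a)$-forms, compatibly with $d$. Hodge types add, because $\tau\,dx+dx'=dz-d\tau\,x$ has type $(1,0)$.

Let $\Gamma=\mathrm{Sp}_4(\mathbb Z)$, let $P$ be the Siegel parabolic, and put $\Gamma_P=\Gamma\cap P$. We obtain direct summands
$$H^m(\mathcal A_2,V)\subset H^{m+2a}(U),\qquad H^m(\Gamma_P,V_{\mathbb C})\subset\mathsf H^{m+2a}.$$
The projections onto them commute with restriction, and the second commutes with $\Phi^*$.

**Proposition 6.1.** *For each eigenform $f\in S_k$ there is a $V$-valued log form $\eta_f$ on $U$, of type $(r-1,r-1)$, such that $\partial\bar\partial\eta_f=0$ and*
$$\operatorname{Av}\eta_f=\eta_f^++c_f\eta_f^-.$$
*The following hold.*

1. *$\Phi^*\eta_f^+=2^r\eta_f^+$, and the classes $[\partial\eta_f^+]\in\mathsf H^{2r-1}$ are linearly independent.*
2. *$\Phi^*\eta_f^-=2^{r-1}\eta_f^-$. The forms $\eta_f^-$ are closed, and their classes in $H^2(\Gamma_P,V_{\mathbb C})$ are linearly independent.*
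3. *$c_f\ne0$ if and only if $L'(f,k/2)\ne0$.*
4. *The class $e_f=[\partial\eta_f]$ extends to $\bar U\setminus B$.*

*Proof.* Let $I_f(s)$ be the representation of $\mathrm{Sp}_4(\mathbb R)$ obtained by normalized induction from $\mathcal D_k\otimes|\det|^s$. Here $\mathcal D_k$ is the discrete series of $\mathrm{PGL}_2(\mathbb R)$, realized on the automorphic forms generated by $f$. Put $K=U(2)$ and
$$C_s^*=\operatorname{Hom}_K\big(\textstyle\bigwedge^*\mathfrak p,\ I_f(s)\otimes V\big).$$
This relative Lie algebra complex is a complex of invariant forms on $\mathcal T_0$.

The map $\Phi$ is the action of the Levi element $\sqrt2\cdot\mathrm{Id}$ followed by scaling the fibres by $\sqrt2$. So $\Phi^*$ acts on $C_s^*$ by $2^{s+3/2}\cdot2^a$. This gives the eigenvalues $2^r$ at $s=\frac12$ and $2^{r-1}$ at $s=-\frac12$.

*The complex is four-dimensional.* By Frobenius reciprocity, the $K$-types $(l_1,l_2)$ of $I_f(s)$ satisfy $l_1-l_2\ge k=2a+4$, and those with equality have multiplicity one.

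The $K$-type $\bigwedge^i\mathfrak p^\pm$ has $l_1-l_2=2$ for $i=1,2$, and $l_1-l_2=0$ for $i=0,3$. The weights of $V$ satisfy $l_1-l_2\le2a$. Equality holds only for the extremal weight $(a,-a)$, which has Hodge type $(a,a)$.

Hence $C_s^*$ consists of one line in each of the types
$$(r-1,r-1),\quad(r,r-1),\quad(r-1,r),\quad(r,r).$$
The line $C_s^2$ uses the lowest $K$-type $(r,-r)$ of $I_f(s)$. Let $\eta_f^\pm$ span $C^2_{\pm1/2}$.

*Its cohomology.* Let $\mathfrak n$ be the Lie algebra of the unipotent radical of $P$. By Kostant's theorem, $H^1(\mathfrak n,V)$ and $H^2(\mathfrak n,V)$ have highest weights $(a,-a-2)$ and $(a-1,-a-3)$. The formula for the cohomology of an induced representation [BoW, III.3.3] then gives the following.

* $C^*_{-1/2}$ has one-dimensional cohomology in degrees $2$ and $3$, and no other.
* $C^*_{1/2}$ has one-dimensional cohomology in degrees $3$ and $4$, and no other.

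In each case the lower group is the Eichler–Shimura line of $f$ in
$$H^1(\mathrm{GL}_2(\mathbb Z),H^m(\mathfrak n,V_{\mathbb C}))\subset H^{m+1}(\Gamma_P,V_{\mathbb C}),$$
with $m=1$ and $m=2$ respectively [Sc]. This proves (2).

In $C^*_{1/2}$ the differential $C^3\to C^4$ must vanish, so $\partial\bar\partial\eta_f^+=0$. Also $d\eta_f^+\ne0$. The complex is stable under conjugation, so both $\partial\eta_f^+$ and $\bar\partial\eta_f^+$ are nonzero. Thus $\partial\eta_f^+$ is not a multiple of $d\eta_f^+$, and it generates $H^3$. This proves (1).

*The Eisenstein series.* For $\varphi\in I_f(s)$, let $E(\varphi,s)$ be the Eisenstein series formed by summing over $\Gamma_P\backslash\Gamma$. By Langlands' formula [MW, Ki], its constant term along the Klingen parabolic vanishes. Its constant term along $P$ is
$$\varphi+c(s)M_\infty(s)\varphi,\qquad c(s)=\frac{L(f,s+\frac{k-1}2)\,\zeta(2s)}{L(f,s+\frac{k+1}2)\,\zeta(2s+1)}.$$
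The archimedean intertwining operator $M_\infty(s):I_f(s)\to I_f(-s)$ is holomorphic for $\operatorname{Re}s>0$.

Since $k\equiv2\pmod4$, we have $L(f,k/2)=0$. This zero cancels the pole of $\zeta(2s)$, and
$$c(\tfrac12)=\frac{L'(f,k/2)}{2\,\zeta(2)\,L(f,k/2+1)}.$$
The constant terms, and hence the Eisenstein series, are therefore holomorphic at $s=\frac12$. So $E(\cdot,\frac12)$ is a $(\mathfrak g,K)$-map.

Put $\eta_f=E(\eta_f^+,\frac12)$. Then $\partial\bar\partial\eta_f=0$, and $\operatorname{Av}\eta_f$ is its constant term along $P$. The image of $M_\infty(\frac12)$ is the Langlands quotient, which contains the lowest $K$-type by Vogan's theorem [Kn, Ch. VII and XV]. So $M_\infty(\frac12)\eta_f^+$ is a nonzero multiple of $\eta_f^-$. This proves (3).

*Growth.* In a toroidal chart, the entries of $d\tau$ and $dz$ form a logarithmic frame. Automorphic forms and their derivatives have polynomial growth on Siegel sets. So $\eta_f$ is a log form.

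Near a point of $D\setminus B$, the entry $\tau_{11}$ stays in a compact set. Also $\operatorname{Im}\tau_{22}$ is comparable to $\sum\log(1/|t_i|)$, where the $t_i$ are local equations of the boundary components.

The Klingen constant term vanishes, so the coefficients of $\partial\eta_f$ decay faster than every power of $\operatorname{Im}\tau_{22}$ [MW, I.2.10]. By Stokes' theorem, $\partial\eta_f$ defines a closed current on $\bar U\setminus B$. This proves (4). ∎

**Corollary 6.2.**

1. *The classes $e_f$ lie in $W_{2r}\cap F^r\cap\bar F^r$, and their images form a basis of $\mathcal E_a\otimes\mathbb C$.*
2. *If $\sum\lambda_fe_f\in\mathcal E_a$ is rational, then $\{f:\lambda_f\ne0\}$ is stable under Galois conjugation.*
3. *Every element of $\mathcal E_a\subset G^r(U)$ is $\nu(Z)$ for a homologically trivial cusp cycle $Z$.*

*Proof.* (1) We have $e_f=-[\bar\partial\eta_f]$, so $e_f\in F^r\cap\bar F^r$.

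Integration over a $T_c$-orbit is an iterated residue at a point stratum. It is therefore a morphism of mixed Hodge structures $H^3(\mathcal A_2,V)\to\mathbb Q(-2a-3)$. It is nonzero on the class of the holomorphic Siegel Eisenstein series of weight $a+3$. By (C3), its kernel is $W_{3a+4}$.

This map kills $e_f$, because $\Phi$ acts on the class of the orbit by $2^{2r-1}$ and on the restriction of $e_f$ by $2^r$. By (C3), $F^r\cap\bar F^r$ vanishes on $\operatorname{gr}^W_{3a+4}$. Hence $e_f\in W_{2r}$.

The space $W_{2r}\cap F^r\cap\bar F^r$ injects into $\operatorname{gr}^W_{2r}$. The $e_f$ are independent by Proposition 6.1(1), and their number is $\dim\mathcal E_a$.

(2) The Hecke operators of $\mathrm{Sp}_4$ act rationally on $\mathcal E_a$. Take the operator at $p$ whose Satake transform is the character of the standard representation of $\mathrm{SO}_5$. It is rational, and it acts on $e_f$ by $1+(p+1)p^{-k/2}a_p(f)$. So $\operatorname{Aut}(\mathbb C)$ permutes the lines $\mathbb Ce_f$ as it permutes the eigenforms.

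(3) By Proposition 6.1(4) and strictness, $\mathcal E_a$ lies in the image of $G^r(\bar U\setminus B)$. This group is contained in $W_{2r}H^{2r}_B(\bar U)$, which is spanned by cusp cycles. ∎

## 7. The height argument

**Theorem 7.1.** *Let $Z$ be a cusp cycle that vanishes in $CH^r(\bar U_{\mathbb C})$. Suppose that $\nu(Z)=\sum\lambda_fe_f$ lies in $\mathcal E_a$. Then $\lambda_fL'(f,k/2)=0$ for every $f$.*

Put $dd^c=\frac i\pi\partial\bar\partial$. Give each $L_i=\mathcal O(D_i)$ a smooth conjugation-invariant metric. Let $\omega_i$ be its Chern form, and let $g_i=-\log\|1_{D_i}\|$.

We use arithmetic degrees of hermitian line bundles [BGS]. On stacks they are defined by passing to generically finite projective covers and dividing by the degree. They are symmetric and multilinear, and satisfy the projection formula. On a cycle in characteristic $p$, the arithmetic degree is $\log p$ times the geometric degree. For a rational section $s$ of $M_0$ on an integral $\mathcal W$,
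$$\widehat\deg(\bar M_0\cdots\bar M_m|\mathcal W)=\widehat\deg(\bar M_1\cdots\bar M_m|\operatorname{div}s)-\int_{\mathcal W(\mathbb C)}\log\|s\|\prod_{i\ge1}c_1(\bar M_i).\tag{3}$$

For a cusp cycle $Z=\sum n_SD_S$, write $S=\{i_1<\dots<i_r\}$ and define
$$\omega_Z=\sum n_S\,\omega_{i_1}\cdots\omega_{i_r},\qquad g_Z=\sum n_S\,g_{i_1}\omega_{i_2}\cdots\omega_{i_r},$$
$$h_Z(\,\cdot\,)=\sum n_S\,\widehat\deg(\bar L_{i_1}\cdots\bar L_{i_r}|\,\cdot\,).$$
If $Z$ is homologically trivial, choose a smooth $(r-1,r-1)$-form $\phi_Z$ on $\bar U$ with $dd^c\phi_Z=\omega_Z$. Then
$$\eta_Z=g_Z-\phi_Z$$
is a log form, and $dd^c\eta_Z=0$ on $U$. For any cusp cycle $Z'$, put
$$\langle Z,Z'\rangle=h_Z(Z')-\int_{Z'}\phi_Z.$$
When $Z'$ is also homologically trivial, this is the Beilinson–Bloch height pairing. We prove directly the one property we need.

**Lemma 7.2.** *If $Z$ is rationally trivial and $Z'$ is homologically trivial, then $\langle Z,Z'\rangle=0$.*

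*Proof.* Regard $Z$ and $Z'$ as polynomials in the $\bar L_i$, and let $\hat Z\cdot\hat Z'$ be the arithmetic degree of their product on $\bar U$. Iterating (3) gives
$$\hat Z\cdot\hat Z'=h_Z(Z')+\int\mathcal G'\wedge\omega_Z$$
for a current $\mathcal G'$ with $dd^c\mathcal G'+\delta_{Z'}=\omega_{Z'}$. Substituting $\omega_Z=dd^c\phi_Z$ yields
$$\langle Z,Z'\rangle=\hat Z\cdot\hat Z'-\int\phi_Z\wedge dd^c\phi_{Z'}.$$
This expression is symmetric. So it suffices to prove $h_{Z'}(Z)=\int_Z\phi_{Z'}$.

Extension of the ground field is injective on rational Chow groups, so $Z$ is rationally trivial over $\mathbb Q$. Over $\mathbb Z$, it is thus a rational combination of principal divisors $\operatorname{div}_{\mathcal W}(u)$ on horizontal subvarieties $\mathcal W$, and of vertical cycles.

By smooth proper base change for stacks [BE], the class of $Z'$ vanishes in the $\ell$-adic cohomology of every geometric special fibre. So $h_{Z'}$ vanishes on vertical cycles. By (3) and the Poincaré–Lelong formula,
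$$h_{Z'}(\operatorname{div}_{\mathcal W}u)=\int_{\mathcal W(\mathbb C)}\log|u|\;dd^c\phi_{Z'}=\int_{\operatorname{div}u}\phi_{Z'}.$$
Summing these identities proves the lemma. ∎

**Lemma 7.3.** *Let $Z$ be a homologically trivial cusp cycle. For $t\gg0$ there is a smooth invariant $(r-1,r-1)$-form $\vartheta$ on $\Omega_t$ such that:*

1. *$dd^c\vartheta=0$;*
2. *$\vartheta\approx(\Phi^*-2^r)\operatorname{Av}\eta_Z$ on $\mathcal T_t$;*
3. *$\int_{Z'}\vartheta=-2^{r-1}\langle Z,Z'\rangle$ for every cusp cycle $Z'$.*

*Proof.* On the toric scheme, $\Phi^*D_i=2D_i$. So $u_i=\Phi^*g_i-2g_i$ is smooth on $\Omega_t$, and $\Phi^*\omega_i=2\omega_i+dd^cu_i$. Define
$$\sigma=\sum_Sn_S\sum_{m=1}^r u_{i_m}\prod_{l<m}(2\omega_{i_l})\prod_{l>m}\Phi^*\omega_{i_l},\qquad\vartheta=\operatorname{Av}\big(\sigma-(\Phi^*-2^r)\phi_Z\big).$$

Expand $(\Phi^*-2^r)g_Z$ as a telescoping sum. On $\mathcal T_t$ we have $g_i\,dd^cu\equiv u\,\omega_i$ modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$, for any smooth function $u$. It follows that $(\Phi^*-2^r)g_Z\equiv\sigma$ modulo the same subspace. This gives (2). It also gives (1) on $\mathcal T_t$, and hence on $\Omega_t$ by continuity.

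For (3), let $\mathcal W$ be the proper toric scheme over $\mathbb Z$ covering a stratum of $Z'$. The formal description of $\bar U$ is valid **over $\mathbb Z$**. It therefore gives isometries of hermitian line bundles on $\mathcal W$,
$$\Phi^*\bar L_i\cong\bar L_i^{\otimes2}\otimes(\mathcal O,\ \|1\|=e^{-u_i}).$$
The map $\Phi$ has degree $2^{r-1}$ on $\mathcal W$. The projection formula, multilinearity and formula (3) now give
$$(2^{r-1}-2^r)\,h_Z(\mathcal W)=\int_{\mathcal W(\mathbb C)}\sigma.$$
Likewise, the integral of $(\Phi^*-2^r)\phi_Z$ over $\mathcal W(\mathbb C)$ is $(2^{r-1}-2^r)$ times that of $\phi_Z$. Averaging does not change these integrals. ∎

**Proof of Theorem 7.1.** Let $\Pi$ be the projector on $\mathsf H^{2r-2}$ onto the $2^{r-1}$-eigenspace of $\Phi^*$ in the summand $H^2(\Gamma_P,V_{\mathbb C})$. Since $H^2(\mathcal A_2,V)=0$,
$$\Pi\text{ kills every class restricted from }H^{2r-2}(U).\tag{4}$$

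*Step 1: comparison with Eisenstein forms.* The pair $(\omega_Z,d^cg_Z)$ represents the class of $Z$ in $H^{2r}_D(\bar U)$. It is cohomologous to $(0,d^c\eta_Z)$. Since $H^{2r-1}(\bar U)$ is pure, the class $[\partial\eta_Z]=-[\bar\partial\eta_Z]$ lies in $W_{2r}\cap F^r\cap\bar F^r$. Its image in $\operatorname{gr}^W_{2r}$ is $\epsilon\,\nu(Z)$, for a nonzero normalizing constant $\epsilon$.

By Corollary 6.2(1), $[\partial\eta_Z]=\epsilon\sum\lambda_fe_f$. Put $\theta=\eta_Z-\epsilon\sum\lambda_f\eta_f$. The log forms $\partial\theta$ and $\bar\partial\theta$ are exact, so they have primitives in $F^r$ and $\bar F^r$ respectively. Subtracting these primitives from $\theta$ gives a closed form $\chi$ on $U$ with $\operatorname{Av}\chi\approx\operatorname{Av}\theta$. By Proposition 6.1 and Lemma 7.3(2),
$$\vartheta\approx(\Phi^*-2^r)\operatorname{Av}\chi-2^{r-1}\epsilon\sum_f\lambda_fc_f\,\eta_f^-.\tag{5}$$

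*Step 2: making $\vartheta$ closed near $B$.* The forms $\partial\vartheta$ and $\bar\partial\vartheta$ are closed, and their sum is exact. So their classes in $H^{2r-1}(B)$ lie in $F^r\cap\bar F^r$. This intersection is zero, because $B$ is proper and so $H^{2r-1}(B)$ has weights at most $2r-1$.

Since $H^*(B)=\varinjlim_t H^*(\Omega_t/\Lambda)$, both forms are exact once $t$ is large. By Lemma 5.1(1), there are invariant forms $\beta\in F^r$ and $\beta'\in\bar F^r$ on $\Omega_t$ such that $\vartheta'=\vartheta-\beta-\beta'$ is closed.

*Step 3: the vanishing $\Pi[\vartheta']=0$.* The forms $\beta$ and $\beta'$ vanish on subvarieties of dimension $r-1$. By Lemmas 7.2 and 7.3(3), $\int_{Z'}\vartheta'=0$ for every homologically trivial cusp cycle $Z'$.

The functional $Z'\mapsto\int_{Z'}\vartheta'$ therefore factors through the span of the cusp cycles in $H_{2r-2}(\bar U)$. Extend it to a class $y\in H^{2r-2}(\bar U,\mathbb C)$. Then $[\vartheta']-y$ restricts to zero on every component of $B$, since the homology of a smooth complete toric variety is spanned by its strata.

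By the Mayer–Vietoris spectral sequence, the kernel of restriction from $H^{2r-2}(B)$ to the components is built from subquotients of the groups $H^{2p}(D_S)$ with $p\le r-2$. On such a group $\Phi^*$ acts by $2^p$. So the image of $[\vartheta']-y$ in $\mathsf H^{2r-2}$ has no $2^{r-1}$-eigencomponent. By (4), $\Pi[\vartheta']=0$.

*Step 4.* We have $\vartheta'\approx\vartheta$, and the right side of (5) is closed. Applying $\Pi$, and using (2) and (4), we get $\sum\lambda_fc_f[\eta_f^-]=0$. The theorem follows from parts (2) and (3) of Proposition 6.1. ∎

## 8. Proofs of the main theorems

Write $U_a$ for the variety $U$ of §5. Fix $n$ and $j$, and let
$$\gamma:V_{a,a}\to H^{2j-4}(C[n]),\qquad\gamma':H^{2j-4}(C[n])\to V_{a,a}$$
be equivariant maps. Through (1), they induce maps $\gamma_*:\mathcal E_a\to G^j(X)$ and $\gamma'_*:G^j(X)\to\mathcal E_a$.

**Lemma 8.1.** *The maps $\gamma_*$ and $\gamma'_*$ are induced by algebraic correspondences between $\bar U_a$ and $\bar X$. These correspondences preserve support over the zero-dimensional cusp of $\mathcal A_2^*$ and commute with $\nu$.*

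*Proof.* Let $J$ be the Jacobian of $C$. Using the summand $V_{a,a}\subset H^{2a}(J^a)$, regard $\gamma$ and $\gamma'$ as invariant classes in $H^*(C[n]\times J^a)$.

This algebra is generated by the $D_I$ and by classes of degree one. By invariant theory, its invariants are generated by the $D_I$ and by Chern classes of pullbacks of the Poincaré bundle. Here $C$ maps to $J$ by $x\mapsto\mathcal O(2x)\otimes\omega_C^{-1}$.

All these divisor classes are defined on $X^\circ\times_{\mathcal A_2}U_a$. So $\gamma$ and $\gamma'$ are represented by relative cycles. Take their closures in $\bar X\times\bar U_a$.

The closures lie in the fibre product over $\mathcal A_2^*$. They therefore act compatibly on Chow groups with supports and on the long exact sequences for cohomology with supports, over any closed subset of $\mathcal A_2^*$. Over $\mathcal A_2$ they induce morphisms of derived direct images [CH], so they respect the Leray filtrations.

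The groups $G$ of both $X$ and $U_a$ come only from $H^3$ of local systems on $\mathcal A_2$. A map of such local systems is determined on the fibre at $C$. So the induced maps are $\gamma_*$ and $\gamma'_*$. ∎

**Proof of Theorem B.** Let $a$ be even with $2a\le n$, and put $k=2a+4$. The functional equations in weight $k$ have sign $+1$. So $(N_k)$ says that each Galois orbit contains a form with nonzero central value. Nonvanishing of the central value is Galois invariant [Sh]. Hence $\mathcal E_a=0$ by (C3), and only odd $a$ contribute to (1).

Let $w\in G^j(X)$. By (1), Corollary 6.2(3) and Lemma 8.1, we have $w=\nu(Z)$ for a homologically trivial cycle $Z$ on $\bar X$ supported over the zero-dimensional cusp. That locus is the image of $\overline{\mathcal M}_{0,n+4}$. So, up to rational equivalence within that locus, $Z$ is a combination of boundary strata. By Proposition 4.1, the image of $\mu(w)$ in Chow is $Z$.

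Suppose that $Z=0$ in Chow. For every odd $a$ with $2a\le n$ and every $\gamma'$, the class $\gamma'_*Z$ is represented by a rationally trivial cusp cycle. Its invariant is $\nu(\gamma'_*Z)=\gamma'_*w\in\mathcal E_a$. Write $\gamma'_*w=\sum\lambda_fe_f$.

By Theorem 7.1 and Corollary 6.2(2), the set $\{f:\lambda_f\ne0\}$ is a union of Galois orbits, all of whose members have $L$-functions vanishing to order greater than one. By $(N_{2a+4})$, this set is empty. So $\gamma'_*w=0$ for all $\gamma'$, and $w=0$ by (1).

We have shown that the composite
$$G^j(X)\overset{\mu}{\twoheadrightarrow}\ker\big(\mathsf P^j(\bar X)\to H^{2j}(\bar X)\big)\to R^j(\bar X)$$
is injective. Hence $\mu$ is an isomorphism and $\mathsf P^j(\bar X)=R^j(\bar X)$. The formula for the kernel is (1). ∎

**Lemma 8.2.** *If the eigenforms in $S_k$ form a single Galois orbit, then $(N_k)$ holds.*

*Proof.* For $F\in S_k$, the completed $L$-function is
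$$L^*(F,s)=\int_1^\infty F(iy)\big(y^s+(-1)^{k/2}y^{k-s}\big)\frac{dy}y.$$
Since $S_k\ne0$, it contains $F=\Delta E_4^m$ if $4\mid k$, and $F=\Delta E_6E_4^m$ otherwise, for a suitable $m\ge0$. Here $\Delta$ is the discriminant form.

In both cases $F(iy)>0$ for $y>1$, because $E_6(iy)$ is increasing and vanishes at $y=1$. So $L^*(F,s)$ has positive central value in the first case and positive central derivative in the second. By linearity, the corresponding quantity is nonzero for some eigenform. ∎

**Proof of Theorem A(2)–(4).** Maeda's conjecture asserts in particular that the characteristic polynomial of $T_2$ on $S_k$ is irreducible. It has been verified for $k\le14000$ [GM]. Lemma 8.2 and Theorem B give (2). They give the same statement for all $n$ under Maeda's conjecture.

The representation $V_{a,a}$ occurs in $H^*(C[n])$ only if $2a\le n$. The first odd $a$ with $S_{2a+4}\ne0$ is $a=7$, and $\dim S_{18}=1$. So the kernel of the cycle class map vanishes for $n\le13$.

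For $n=14$, the representation $V_{7,7}$ occurs only in $H^1(C)^{\otimes14}$, which forces $j=9$. By Schur–Weyl duality and the Koszul sign rule, its multiplicity space is the irreducible representation of $\mathfrak S_{14}$ of type $(2^7)$. This has dimension $429$.

By [CKPPPS, Thms. 1.2 and 1.3], $\mathsf Q$ vanishes in cohomology but not in $\mathsf P^9(\overline{\mathcal M}_{2,14})$. By (2), it is therefore nonzero in Chow. It generates the kernel by irreducibility. This proves (4).

Finally, forgetful pullback is injective on Chow groups, so the kernel is nonzero for every $n\ge14$. This proves (3). ∎
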